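\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\newtheorem{notn}[thm]{Notation}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\F}{\textup{F}}
\newcommand{\FP}{\textup{FP}}
\newcommand{\sW}{\mathcal W}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\smin}{\smallsetminus}
\newcommand{\wY}{\widetilde Y}

\begin{document}

\title{Finiteness lengths of Abels's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

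\subjclass[2020]{20F65, 20F16, 20J05, 55U10}
\begin{abstract}
Abels's group $A_n(R)$ consists of the invertible upper triangular $n\times n$ matrices over a commutative ring $R$ whose first and last diagonal entries are $1$. We determine its finiteness length for all $n$ and all $R$, proving a conjecture of Santos Rego.
\end{abstract}
\maketitle

\section{Finiteness properties of triangular groups}

\begin{defn}
A group $G$ is \emph{of type $\F_m$} if it has a classifying space with finite $m$-skeleton. It is \emph{of type $\FP_m$} if the trivial module $\ZZ$ has a projective resolution over $\ZZ G$ which is finitely generated in degrees $\le m$. The \emph{finiteness length} $\phi(G)$ is the supremum of the $m\ge0$ for which $G$ is of type $\F_m$.
\end{defn}

Both $\F_1$ and $\FP_1$ mean that $G$ is finitely generated. For $m\ge2$, type $\F_m$ is equivalent to type $\FP_m$ together with finite presentability. These properties pass to retracts and to extensions, and a group shares them with its subgroups of finite index. We use two standard criteria.
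\begin{itemize}
\item[(a)] Suppose that $G$ acts on an $(m-1)$-connected poset, with finitely many orbits of simplices and with simplex stabilizers of type $\F_m$. Then $G$ is of type $\F_m$; see \cite{Brown} and \cite[\S7.3]{Geoghegan}. (Topological terms applied to a poset refer to its order complex.)
\item[(b)] $G$ is of type $\FP_m$ if $\colim H^i(G;N_\alpha)=0$ for all $i\le m$ and all direct systems of $G$-modules with $\colim N_\alpha=0$. This is due to Bieri and Eckmann \cite[Thm.~1.3]{Bieri}.
\end{itemize}

\begin{defn}
Let $R$ be a commutative ring with $1\ne0$, let $Q$ be a subgroup of $R^\times$, and let $E$ be a subset of $[n]=\{1,\dots,n\}$. We write $T_n(R,Q;E)$ for the group of upper triangular $n\times n$ matrices $g$ over $R$ such that $g_{ii}\in Q$ for all $i$ and $g_{ii}=1$ for $i\in E$. Put
\[
\gap(E)=\min\{\,j-i-1 \mid i,j\in E,\ i<j\,\},
\]
which is $\infty$ if $|E|\le1$.
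\end{defn}

\begin{expl}\label{expl-abels}
For $E=[n]$ we get the unitriangular group $U_n(R)$. For $n=2$ and $|E|=1$ we get the affine group $R\rtimes Q$. For $E=\emptyset$ and $Q=R^\times$ we get the Borel subgroup $B_n(R)$ of $\textup{GL}_n(R)$. Write $B^\circ_2(R)=B_2(R)\cap\textup{SL}_2(R)$. When $R$ is the ring of $S$-integers in a global function field, these Borel subgroups have finiteness length $|S|-1$, by a theorem of Bux \cite{Bux}.

The case which concerns us most is
\[
A_n(R,Q)=T_n(R,Q;\{1,n\}),\qquad A_n(R)=A_n(R,R^\times).
\]
Here the additive group of $R$, placed in the upper right corner, is central. Abels \cite{Abels} showed that $A_4(\ZZ[1/p])$ is nevertheless finitely presented, and Abels and Brown \cite{AbelsBrown} showed that $\phi(A_n(\ZZ[1/p]))=n-2$. Santos Rego \cite[\S1.2]{SantosRego} conjectured that
\begin{equation}\label{eqn-conj}
\phi(A_n(R))=\min\{\,n-2,\ \phi(B_2^\circ(R))\,\}\qquad(n\ge2)
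\end{equation}
whenever $R$ is finitely generated as a ring but not as an abelian group. For such $R$ he proved that $\phi(A_n(R))\le\phi(B_2^\circ(R))$, and he determined when $A_n(R)$ is finitely generated or finitely presented, recovering an unpublished theorem of Strebel. He also verified~\eqref{eqn-conj} for certain rings of $S$-integers. For general $R$, this left open the lower bound beyond finite presentability, as well as the upper bound $n-2$ for $n\ge4$.
\end{expl}

Some subgroups of $T_n(R,Q;E)$ will be needed. Let $N\subset[n]$, and let $\prec$ be a strict partial order on $N$ such that $i\prec j$ implies $i<j$. Let $T(N,\prec)$ be the group of $N\times N$ matrices $g$ whose diagonal entries are restricted by $Q$ and $E$ as before, and whose off-diagonal entries $g_{ij}$ vanish unless $i\prec j$.

\begin{lem}\label{lem-peel}
Suppose that $j\in N\smin E$ is minimal or maximal for $\prec$. Then for some $r\ge0$ there is an extension
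\[
1\to R^r\rtimes Q\to T(N,\prec)\to T(N\smin\{j\},\prec)\to1,
\]
where $Q$ acts on $R^r$ by scalar multiplication.
\end{lem}

\begin{proof}
If $j$ is minimal, then column $j$ vanishes off the diagonal. Deleting row $j$ and column $j$ is therefore a surjective homomorphism. The kernel consists of the matrices which agree with the identity outside row $j$, so it has the stated form. If $j$ is maximal, exchange rows and columns.
\end{proof}

\section{Tame modules and posets of submodules}

\begin{defn}[\cite{BieriStrebel,BieriGroves}]
Let $Q$ be a finitely generated abelian group and $M$ a finitely generated $\ZZ Q$-module. The nonzero homomorphisms $\chi\colon Q\to\RR$, taken up to positive multiples, form a sphere. Let $\Sigma^c_M$ be the set of those $\chi$ in the sphere for which $M$ is not finitely generated over the monoid ring of $\{q\in Q\mid\chi(q)\ge0\}$. For $m\ge1$, we call $M$ \emph{$m$-tame} if every subset of $\Sigma^c_M$ with at most $m$ elements lies in an open hemisphere. Finite generation of $M$ is part of the condition.
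\end{defn}

Our main result is the following. Its proof is completed in section~\ref{sec-defects}.

\begin{thm}\label{thm-main}
Let $R$ be a commutative ring whose additive group is not finitely generated, and let $Q\subset R^\times$ be a finitely generated subgroup. For $n\ge2$, $E\subset[n]$ and $m\ge1$, the following are equivalent:
\begin{itemize}
\item[(i)] $T_n(R,Q;E)$ is of type $\F_m$;
\item[(ii)] $T_n(R,Q;E)$ is of type $\FP_m$;
\item[(iii)] $m\le\gap(E)$, and $R$ is $m$-tame as a $\ZZ Q$-module.
\end{itemize}
\end{thm}

If the additive group of $R$ is finitely generated, then the groups in question are polycyclic and have infinite finiteness length.

\begin{cor}\label{cor-conj}
Formula~\eqref{eqn-conj} holds for every commutative ring $R$ whose additive group is not finitely generated. For such $R$ and all $n\ge2$, we also have $\phi(B_n(R))=\phi(B_2^\circ(R))$.
\end{cor}

\begin{proof}
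Suppose that $R^\times$ is not finitely generated. Each group in the statement surjects onto $R^\times$, except for $A_2(R)\cong R$. So all the finiteness lengths are $0$.

Otherwise take $Q=R^\times$ and choose a torsion-free subgroup $Q_0\subset Q$ of finite index. The group $B_2^\circ(R)$ has a subgroup of finite index isomorphic to $R\rtimes\{q^2\mid q\in Q_0\}$, and the latter has finite index in $R\rtimes Q$. So $\phi(B_2^\circ(R))=\phi(R\rtimes Q)$. Now apply the theorem to $R\rtimes Q$, to $A_n(R)$ and to $B_n(R)$.
\end{proof}

\begin{expl}
For a ring $\mathcal O_S$ of $S$-integers in a global function field, we obtain
\[
\phi(A_n(\mathcal O_S))=\min\{n-2,|S|-1\}.
\]
In particular, for all $m$ and every prime $p$ there is a soluble linear group of type $\F_m$ with an infinite central subgroup of exponent $p$. For the rings
\[
R_\ell=\ZZ[x,x^{-1},(1+x)^{-1},\dots,(\ell+x)^{-1},1/\ell!]\qquad(\ell\ge1)
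\]
it is known that $\phi(B_2^\circ(R_\ell))=\ell+1$, by work of Kochloukova and of Kropholler and Mullaney; see \cite[\S1.1]{SantosRego}. Hence $\phi(A_n(R_\ell))=\min\{n-2,\ell+1\}$.
\end{expl}

The number $\gap(E)$ enters the proof as the dimension of a poset on which the group acts.

\begin{notn}\label{notn-poset}
Elements of $R^n$ are row vectors, and matrices act on the right.
\begin{itemize}
\item[(i)] For $S\subset[n]$, let $R^S\subset R^n$ be spanned by the basis vectors with indices in $S$. Let $\sW(n)$ be the set of submodules $R^Su$ with $S\subset[n]$ and $u\in U_n(R)$, ordered by inclusion.
\item[(ii)] We call $S$ the \emph{type} of $W=R^Su$. It is determined by $W$, being the set of positions in which a vector of $W$ can have its first nonzero coordinate.
\item[(iii)] For $a\ge1$ and $d\ge0$ with $a+d<n$, let $X_n(a,d)\subset\sW(n)$ consist of the submodules whose type $S$ satisfies $[a]\subset S\subset[a+d]$.
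\end{itemize}
\end{notn}

For an invertible diagonal matrix $t$ we have $R^Sut=R^St^{-1}ut$. So $B_n(R)$ acts on these posets, preserving types.

\begin{lem}\label{lem-flags}
Every chain $W_0\subset\dots\subset W_k$ in $\sW(n)$ has the form $R^{S_0}u\subset\dots\subset R^{S_k}u$ for a single $u\in U_n(R)$.
\end{lem}

\begin{proof}
The types $S_l$ increase with $l$, by~\ref{notn-poset}(ii). For $i\in S_k$, let $l$ be least with $i\in S_l$, and take as row $i$ of $u$ a vector in $W_l$ whose first nonzero coordinate is a $1$ in position $i$. Take the other rows from the identity matrix. Then $R^{S_l}u\subset W_l$. Conversely, the first nonzero coordinate of a nonzero vector in $W_l$ has its position in $S_l$, so it can be cleared by subtracting an element of $R^{S_l}u$. Repeating this gives equality.
\end{proof}

It follows that $X_n(a,d)$ has dimension $d$, and that $U_n(R)$ has finitely many orbits on its simplices.

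\begin{thm}\label{thm-conn}
For every commutative ring $R\ne0$, the poset $X_n(a,d)$ is $(d-1)$-connected.
\end{thm}

\begin{prop}\label{prop-top}
Let $n\ge3$, and suppose that some unit of $R$ is not integral over $\ZZ$. Then $H_{n-2}(X_n(1,n-2);\ZZ)$ is not finitely generated as a module over $A_n(R)$.
\end{prop}

These two statements are proved in section~\ref{sec-monoepi}. They account for the number $n-2$ in~\eqref{eqn-conj}. The stabilizers are assembled, by lemma~\ref{lem-peel}, from the metabelian groups $R^r\rtimes Q$. For those we need the following.

\begin{prop}\label{prop-metab}
Let $Q$ be a finitely generated abelian group, $M$ a $\ZZ Q$-module and $m\ge1$.
\begin{itemize}
\item[(i)] If $M\rtimes Q$ is of type $\FP_m$, then $M$ is $m$-tame.
\item[(ii)] If $M$ is $m$-tame, then $M\rtimes Q$ is of type $\F_m$.
\end{itemize}
\end{prop}

This is the split case of the $\FP_m$-conjecture of Bieri and Groves \cite{BieriGroves}. Part (i) is a theorem of Kochloukova \cite{Kochloukova}, extending work of \AA berg \cite{Aberg} and Noskov \cite{Noskov}, and we quote it. Published cases of (ii) include $m=2$ \cite{BieriStrebel}, $m=3$ \cite{BieriHarlander}, groups of finite rank \cite{Aberg}, and $\ZZ$-torsion modules of Krull dimension one \cite{Kochloukova}. These do not cover the modules $R^r$ for general $R$, so section~\ref{sec-defects} includes a proof of (ii).

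\begin{rem}
The method has a loose parallel in work of Boavida de Brito and Weiss \cite{BoavidaWeiss}, which suggested cancellation by factorization and the term ``defect''. They find a finite presentation of a truncated configuration category by means of a \emph{defect}, a function on simplices which cannot grow under face operators and which cuts out a homotopically finite piece below any bound. The simplices of large defect cancel in pairs, the pairing being given by factoring an arrow through an intermediate object. In section~\ref{sec-monoepi} we use factorization through an intermediate module to cancel cycles. In section~\ref{sec-defects} we use a defect together with cancellation in pairs. No theorem of \cite{BoavidaWeiss} is needed.

The use of coset complexes for Abels's groups goes back to Abels and Holz \cite{AbelsHolz}, and simple connectivity of such complexes is the basis of \cite{SantosRego}. When $R$ is a field, $X_n(1,n-2)$ is an open hemisphere complex in a spherical building, and its connectivity follows from a theorem of Schulz \cite{Schulz}. The volume argument for proposition~\ref{prop-top} is an algebraic version of the arguments with products of trees in \cite{Aberg,Bux}. The idea of pushing supports into a Euclidean ball, used in section~\ref{sec-defects}, is due to Bieri and Strebel \cite{BieriStrebel}.
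\end{rem}

\section{Mono-epi factorizations}\label{sec-monoepi}

Theorem~\ref{thm-conn} is proved by induction on $d$, for all $a$ at once. The first step is to make $X_n(a,d)$ functorial in the module $R^a$.

\subsection{Adding an intermediate coordinate}
Fix $b\ge1$. Put $V_d=R^{d+b}$, and let $\sW_d\subset\sW(d+b)$ consist of the submodules whose type is contained in $[d]$. For a finitely generated free $R$-module $L$, let $P_d(L)$ be the set of pairs
\[
(W,f),\qquad W\in\sW_d,\quad f\colon L\to V_d/W\ \text{linear}.
\]
Declare $(W_1,f_1)\le(W_2,f_2)$ if $W_1\subset W_2$ and $f_2$ is the reduction of $f_1$. Precomposition makes $P_d$ a contravariant functor of $L$. The poset $P_d(0)$ is contractible, since $W=0$ gives a least element.

For $n=a+d+b$ there is an isomorphism of posets
\begin{equation}\label{eqn-graph}
P_d(R^a)\cong X_n(a,d),\qquad (W,f)\mapsto\{(l,v)\in R^a\oplus V_d\mid v+W=f(l)\}.
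\end{equation}
Indeed, an element $R^Su$ of $X_n(a,d)$ projects onto $R^a$. The kernel $W$ of this projection is spanned by the rows of $u$ with indices in $S\smin[a]$. The first $a$ rows determine $f$, and they can be chosen to realize any $f$.

Now let $d\ge1$. For $x$ in the dual module $L^*$, define a split monomorphism
\[
j_x\colon L\to L\oplus R,\qquad j_x(l)=(l,-x(l)).
\]

\begin{lem}\label{lem-cyl}
As a set, $P_d(L)$ is the disjoint union of a subposet $P'\cong P_{d-1}(L\oplus R)$ and subposets $P_x\cong P_{d-1}(L)$, one for each $x\in L^*$. Write $\pi_x\colon P'\to P_x$ for the map $P_{d-1}(j_x)$. The only order relations between different subposets are these: for $z\in P_x$ and $z'\in P'$, we have $z\le z'$ if and only if $z\le\pi_x(z')$.
\end{lem}

\begin{proof}
Write $V_d=Re\oplus V_{d-1}$, where $e$ is the first basis vector. Let $(W,f)\in P_d(L)$.

If the type of $W$ does not contain $1$, then $W\subset V_{d-1}$ belongs to $\sW_{d-1}$. We can write $f(l)=x(l)e+f_0(l)$ uniquely, with $x\in L^*$ and $f_0\colon L\to V_{d-1}/W$. The pairs with a given $x$ make up $P_x$. Pairs with different $x$ are incomparable.

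If the type of $W$ contains $1$, then $W'=W\cap V_{d-1}$ belongs to $\sW_{d-1}$, and $V_{d-1}/W'\to V_d/W$ is an isomorphism. Let $y\in V_{d-1}/W'$ correspond to the class of $e$. Then $W$ is determined by $(W',y)$, and every such pair occurs. So $(W,f)$ amounts to $W'$ together with the linear map
\[
L\oplus R\to V_{d-1}/W',\qquad(l,c)\mapsto f(l)+cy.
\]
This identifies the subposet $P'$ of these pairs with $P_{d-1}(L\oplus R)$.

No element of $P'$ lies below an element of $P_x$. An element $(W_0,f_0)$ of $P_x$ lies below $(W,f)\in P'$ exactly when $W_0\subset W'$ and $x(l)y+f_0(l)=f(l)$ modulo $W'$ for all $l$. That is the condition in the lemma.
\end{proof}

\begin{lem}\label{lem-null}
Each inclusion $i_x\colon P_{d-1}(L)\cong P_x\to P_d(L)$ is nullhomotopic.
\end{lem}

\begin{proof}
By lemma~\ref{lem-cyl} we have $\pi_x(z')\le z'$, so $i_x\pi_x$ is homotopic to the inclusion of $P'$. Hence, for any linear map $p\colon L\oplus R\to L$, the homotopy class of
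\[
i_x\circ P_{d-1}(pj_x)=i_x\circ\pi_x\circ P_{d-1}(p)
\]
does not depend on $x$.

Let $\psi$ be an endomorphism of $L$, and let $l_0\in L$. We can factor $\psi$ as
\[
L\xrightarrow{\ j_x\ }L\oplus R\xrightarrow{\ p\ }L,\qquad p(l,c)=\psi(l)+(c+x(l))\,l_0.
\]
For $\xi\in L^*$ the same $p$ satisfies $pj_{x+\xi}=\psi-\xi(-)\,l_0$. Therefore
\begin{equation}\label{eqn-move}
i_x\circ P_{d-1}(\psi)\ \simeq\ i_{x+\xi}\circ P_{d-1}\big(\psi-\xi(-)\,l_0\big).
\end{equation}
Start with $\psi=\textup{id}$. Apply~\eqref{eqn-move} repeatedly, letting $l_0$ run through a basis of $L$ and $\xi$ through the dual basis. This shows that $i_x$ is homotopic to a map $i_{x'}\circ P_{d-1}(\psi)$ in which $\psi$ is the zero endomorphism. Such a map factors through the contractible poset $P_{d-1}(0)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-conn}]
By~\eqref{eqn-graph} it suffices to show that $P_d(L)$ is $(d-1)$-connected for all $L$. For $d=0$ this says that it is nonempty, which is clear. Let $d\ge1$.

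Lemma~\ref{lem-cyl} describes $P_d(L)$ as the Grothendieck construction of the diagram formed by the maps $\pi_x$. By \cite{Thomason}, it is homotopy equivalent to the union $Z$ of their mapping cylinders, glued along $P'$. Thus
\[
Z=\Big(\coprod_xP_x\Big)\cup_{L^*\times P'}\big(\textup{cone}(L^*)\times P'\big),
\]
where $L^*$ is discrete. Choose a vertex $z'$ of $P'$. Let $Z_0\subset Z$ be the union of the $P_x$ and the tree $\textup{cone}(L^*)\times\{z'\}$.

The pair $(\textup{cone}(L^*),L^*)$ is $0$-connected, and $(P',z')$ is $(d-2)$-connected by induction. Their product pair is therefore $(d-1)$-connected, and so is $(Z,Z_0)$. On the other hand, $Z_0$ is homotopy equivalent to the wedge of the $P_x$. The inclusion $Z_0\to Z$ is nullhomotopic on each wedge summand, by lemma~\ref{lem-null}. A based map of CW-spaces which is freely nullhomotopic is also based nullhomotopic, so $Z_0\to Z$ is nullhomotopic. As it is $(d-1)$-connected as well, $Z$ is $(d-1)$-connected.
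\end{proof}

\subsection{Top cycles and the proof of proposition~\ref{prop-top}}
Let $n\ge3$, $X=X_n(1,n-2)$ and $H=H_{n-2}(X;\ZZ)$. Since $X$ has dimension $n-2$, the group $H$ is the group of simplicial $(n-2)$-cycles. Among the $(n-2)$-simplices are the flags
\[
\Phi(u)=\big(R^{[1]}u\subset R^{[2]}u\subset\dots\subset R^{[n-1]}u\big),\qquad u\in U_n(R).
\]
These are distinct, because the stabilizer of $\Phi(1)$ in $U_n(R)$ is trivial. Let $\mu$ be the homomorphism from the group of $(n-2)$-chains to the free abelian group on the set $R^{n-1}$ which takes $\Phi(u)$ to the point $(u_{12},u_{23},\dots,u_{n-1,n})$, and takes all other simplices to zero. The next lemma is proved in appendix~\ref{sec-app}.

\begin{lem}\label{lem-marginal}
Let $c\in H$ and $1\le k\le n-1$. The projection $R^{n-1}\to R^{n-2}$ which forgets coordinate $k$ takes $\mu(c)$ to zero.
\end{lem}

\begin{lem}\label{lem-cycle}
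For $x_1,\dots,x_n\in R$ there exists $\omega\in H$ such that
\[
\mu(\omega)=\sum_{\tau}\textup{sign}(\tau)\,\big[(x_{\tau(1)},\ x_{\tau(1)}+x_{\tau(2)},\ \dots,\ x_{\tau(1)}+\dots+x_{\tau(n-1)})\big],
\]
where $\tau$ runs over the permutations of $[n]$.
\end{lem}

\begin{proof}
Let $h_l$ be the complete symmetric polynomial of degree $l$, with $h_0=1$ and $h_l=0$ for $l<0$. Let $u_\tau\in U_n(R)$ have the entry $h_{j-k}(x_{\tau(1)},\dots,x_{\tau(k)})$ in position $(k,j)$. If we exchange $\tau(k)$ and $\tau(k+1)$, only row $k$ changes. It changes by a multiple of row $k+1$, because
\[
h_l(\mathbf x,y)-h_l(\mathbf x,z)=(y-z)\,h_{l-1}(\mathbf x,y,z).
\]
So the flag $\Phi(u_\tau)$ changes at most in its $k$-th term. It follows that the faces of $\omega=\sum_\tau\textup{sign}(\tau)\,\Phi(u_\tau)$ cancel in pairs.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-top}]
Let $q\in R^\times$ be non-integral. The elements $f(q)$, for monic $f\in\ZZ[t]$, form a multiplicative set not containing $0$. Choose a prime ideal disjoint from it, and let $\KK$ be the field of fractions of the quotient. The image of $q$ in $\KK$ is still non-integral. So it is either transcendental over the prime field, or an algebraic number which is not an algebraic integer. In both cases the subfield it generates has a non-archimedean absolute value with $|q|>1$. Extend this absolute value to $\KK$.

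A \emph{box} is a product $B=B_1\times\dots\times B_{n-1}\subset\KK^{n-1}$ of closed balls, with specified radii $r_k>0$. Its \emph{volume} is $\prod r_k$. For $c\in H$, let $c(B)$ be the sum of the coefficients of $\mu(c)$ at the points of $R^{n-1}$ which map into $B$.

Fix $c$, and choose $\rho>0$ bounding the absolute values of all coordinates of all points occurring in $\mu(c)$. If $B$ has volume at least $\rho^{n-1}$, then $r_k\ge\rho$ for some $k$. By the ultrametric inequality, $B_k$ contains the $k$-th coordinates of all these points or of none. Lemma~\ref{lem-marginal} then gives $c(B)=0$.

The map $\mu$ is equivariant for $B_n(R)$, where $U_n(R)$ acts on $R^{n-1}$ by translations and $\textup{diag}(t_1,\dots,t_n)$ multiplies coordinate $k$ by $t_{k+1}/t_k$. The corresponding action on boxes multiplies volumes by $|t_n/t_1|$. In particular $A_n(R)$ preserves volumes.

Suppose that $H$ is finitely generated over $A_n(R)$. By the last two paragraphs, there is a constant $v$ such that $c(B)=0$ for \emph{all} $c\in H$ and all boxes of volume at least $v$. But $\textup{diag}(1,\dots,1,q)$ also acts on $H$, and it multiplies volumes by $|q|>1$. Hence $c(B)=0$ for all $c\in H$ and all boxes.

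Now take $x_i=q^i$ in lemma~\ref{lem-cycle}. These elements are distinct in $\KK$, so the $n!$ points in that lemma have distinct images in $\KK^{n-1}$. A small box $B$ about one of them has $\omega(B)=\pm1$, a contradiction.
\end{proof}

\section{Defects}\label{sec-defects}

We turn to proposition~\ref{prop-metab}(ii). Let $M$ be $m$-tame and $G=M\rtimes Q$. The group $G$ is finitely generated, and for $m\ge2$ it is finitely presented by \cite{BieriStrebel}. So we have to show that it is of type $\FP_m$. Replacing $Q$ by a complement of its torsion subgroup affects neither the hypothesis nor the conclusion. We may therefore assume that $Q=\ZZ^k\subset\RR^k$, and also that $M\ne0$. Characters are identified with vectors by the inner product, so that $\Sigma^c_M$ is a set of unit vectors.

By \cite[Prop.~2.1]{BieriStrebel}, a unit vector $\chi$ lies outside $\Sigma^c_M$ if and only if some $\lambda\in\ZZ Q$ acts on $M$ as the identity and satisfies $\langle\chi,q\rangle>0$ for all $q\in\supp\lambda$. In particular $\Sigma^c_M$ is compact. By tameness we can choose $\varepsilon>0$ so that
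\begin{equation}\label{eqn-eps}
\text{every convex combination of at most $m$ points of $\Sigma^c_M$ has norm $>2\varepsilon$.}
\end{equation}
Call a unit vector \emph{regular} if its distance from every point of $\Sigma^c_M$ is at least $\varepsilon$. The regular vectors form a compact set. Hence there are $\delta>0$ and $\lambda_1,\dots,\lambda_s\in\ZZ Q$, all acting on $M$ as the identity, such that every regular $\chi$ admits an index $j$ with
\begin{equation}\label{eqn-delta}
\langle\chi,q\rangle\ge\delta\quad\text{for all }q\in\supp\lambda_j.
\end{equation}

Let $C'$ be the part in degrees $\le m+1$ of a resolution of $M$ by finitely generated free $\ZZ Q$-modules. Let $C$ be the tensor product over $\ZZ Q$ of $C'$ with the Koszul complex on generators $\theta_1,\dots,\theta_s$ of degree one, where $\partial\theta_j=1-\lambda_j$. Then $C'\subset C$ and $H_0(C)=H_0(C')=M$. The complex $C$ usually has other homology, which will do no harm.

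A $\ZZ Q$-basis of $C'$ and its translates form a $\ZZ$-basis. By induction on the degree, assign to each element $e$ of this $\ZZ$-basis a finite nonempty set $\supp e\subset Q$, compatibly with translations, so that $\supp e$ contains the supports of the basis elements occurring in $\partial e$. The products $e\theta_{j_1}\cdots\theta_{j_r}$ with $j_1<\dots<j_r$ form a $\ZZ$-basis of $C$. Put
\[
\supp(e\theta_{j_1}\cdots\theta_{j_r})=\supp e+\Lambda_{j_1}+\dots+\Lambda_{j_r},\qquad\Lambda_j=\{0\}\cup\supp\lambda_j.
\]
For $A\subset Q$, the basis elements with support in $A$ span a subcomplex $C(A)\subset C$. It is finitely generated over $\ZZ$ if $A$ is finite. Choose $D>0$ bounding the diameters of the supports of all basis elements of $C$. Then $|q|\le D$ for $q\in\Lambda_j$.

Let $Y(A)$ be the simplicial abelian group associated by the Dold--Kan correspondence with $C(A)$, shifted up by one degree. It has a single vertex, and $\pi_iY(A)=H_{i-1}C(A)$. The assignment $A\mapsto Y(A)$ preserves intersections. Put $Y=Y(Q)$. Since $\pi_1Y=M$ and $Q$ acts on $Y$ fixing the vertex, $G$ acts on the universal cover $\wY$. A tilde will always denote a preimage in $\wY$.

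\begin{defn}
The \emph{support} of a simplex of $Y$ is the least set $A\subset Q$ such that the simplex belongs to $Y(A)$. It is finite. The \emph{defect} of the simplex is the radius of the smallest closed ball in $\RR^k$ containing its support, or $0$ if the support is empty.
\end{defn}

Face operators can only shrink supports, and degeneracies preserve them. So the simplices of defect $\le\rho$ form a $Q$-invariant simplicial subset $Y_{\le\rho}$. Up to translation, only finitely many supports occur in it. In particular the defect takes only finitely many values below any bound.

We shall use the following standard fact. Given finitely many simplicial subsets of a simplicial set, the chain complex relative to their union is quasi-isomorphic to the total complex, or iterated mapping cone, of the cube formed by the chain complexes of their intersections.

\begin{lem}\label{lem-defect}
Let $\rho_0=\max\{D/\varepsilon,\ 3D^2/(2\delta)\}$. Then $H_i(\wY,\wY_{\le\rho_0};\ZZ)=0$ for $i\le m$.
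\end{lem}

\begin{proof}
Filter the relative chain complex by the defect, and consider the layer for a value $\rho>\rho_0$. A finite nonempty set has a unique smallest enclosing ball. So the layer is a direct sum indexed by balls $B$ of radius $\rho$. Fix $B$, with center $o$. It is the smallest ball containing a finite set $A\subset B$ if and only if $o$ lies in the convex hull of $A\cap\partial B$.

For $J\subset Q\cap\partial B$, write $C_J$ and $Y_J$ for $C(A)$ and $Y(A)$ with $A=(Q\cap\operatorname{int}B)\cup J$. Filter the summand for $B$ by the number of points in which the support meets $\partial B$. The layers are sums of complexes
\[
\Omega_J=C_*\Big(\wY_J,\ \bigcup_{p\in J}\wY_{J\smin\{p\}}\Big),
\]
where $o$ lies in the convex hull of $J$. We show that each such $\Omega_J$ has no homology in degrees $\le m$. For $p\in J$, put $\chi_p=(o-p)/\rho$.

\emph{Case 1: some $\chi_p$ is regular.} Choose $j$ as in~\eqref{eqn-delta} for $\chi_p$. If $y\in B$, $|y-p|\le D$ and $q\in\supp\lambda_j$, then
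\begin{equation}\label{eqn-inward}
\begin{aligned}
|y+q-o|^2&=|y-o|^2+2\langle q,p-o\rangle+2\langle q,y-p\rangle+|q|^2\\
&\le\rho^2-2\delta\rho+3D^2<\rho^2.
\end{aligned}
\end{equation}
Let $I\subset J\smin\{p\}$. The quotient $C_{I\cup\{p\}}/C_I$ has a basis consisting of those basis elements of $C_{I\cup\{p\}}$ whose support contains $p$. Let $e$ be a basis element of $C$ not involving $\theta_j$, so that
\[
\supp(e\theta_j)=\supp e\ \cup\ (\supp e+\supp\lambda_j).
\]
If either $e$ or $e\theta_j$ belongs to the basis of the quotient (up to sign), then $\supp e$ lies in $B$ and within distance $D$ of $p$. By~\eqref{eqn-inward}, the set $\supp e+\supp\lambda_j$ then lies in the interior of $B$. Hence both $e$ and $e\theta_j$ belong to that basis, while $\lambda_je$ is zero in the quotient. So the basis elements come in pairs, with
\[
\partial(e\theta_j)=(\partial e)\theta_j\pm e .
\]
The quotient is therefore the mapping cone of an isomorphism, and is acyclic.

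It follows that $Y_I\to Y_{I\cup\{p\}}$ is a weak equivalence, and so is $\wY_I\to\wY_{I\cup\{p\}}$. Thus, in the cube $I\mapsto C_*(\wY_I)$ indexed by the subsets of $J$, all edges in direction $p$ are quasi-isomorphisms. So $\Omega_J$ is acyclic.

\emph{Case 2: no $\chi_p$ is regular.} Choose a maximal subset $J_1\subset J$ whose points have pairwise distances $>D$. Each $\chi_p$ with $p\in J$ is within $D/\rho<\varepsilon$ of some $\chi_{p'}$ with $p'\in J_1$, and each $\chi_{p'}$ is within $\varepsilon$ of a point of $\Sigma^c_M$. Since $0$ is a convex combination of the $\chi_p$, some convex combination of at most $|J_1|$ points of $\Sigma^c_M$ has norm at most $2\varepsilon$. By~\eqref{eqn-eps}, $|J_1|>m$.

Let $I\subset J\smin J_1$. No basis element of $C$ has two points of $J_1$ in its support. Therefore
\[
C_{I\cup J_1}/C_I=\bigoplus_{p\in J_1}C_{I\cup\{p\}}/C_I .
\]
A surjection of simplicial abelian groups is a Kan fibration, so we obtain a fibration
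\[
\wY_{I\cup J_1}\longrightarrow\prod_{p\in J_1}Y_{I\cup\{p\}}/Y_I\,,
\]
where the factors are quotient groups. The union of the $\wY_{I\cup(J_1\smin\{p\})}$, for $p\in J_1$, is the preimage of the fat wedge, the subspace where at least one coordinate is the base point. Each factor has a single vertex, so the product cells outside the fat wedge have dimension at least $|J_1|>m$. Hence the pair
\[
\Big(\wY_{I\cup J_1},\ \bigcup_{p\in J_1}\wY_{I\cup(J_1\smin\{p\})}\Big)
\]
is $m$-connected. Up to quasi-isomorphism, $\Omega_J$ is an iterated mapping cone of the chain complexes of these pairs, as $I$ varies. So it has no homology in degrees $\le m$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-metab}\textup{(ii)}]
Call a nonnegatively graded complex $\Omega$ of $\ZZ G$-modules \emph{small} if $\colim\Ext^i_{\ZZ G}(\Omega,N_\alpha)=0$ for $i\le m$ whenever $\colim N_\alpha=0$. Here $\Ext$ is formed in the derived category. Smallness is preserved by extensions and by mapping cones. It holds for complexes of finitely generated free modules, and for complexes with no homology in degrees $\le m$.

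Filter $C_*(\wY_{\le\rho_0})$ by the cardinality of the support. This is a finite filtration. The empty support contributes $\ZZ[G/Q]$, up to quasi-isomorphism, which is small because $H^i(Q;-)$ commutes with direct limits. The group $Q$ acts freely on the nonempty supports, with finitely many orbits. The orbit of $A$ contributes the complex induced from $M$ to $G$ by
\[
C_*\Big(\wY(A),\ \bigcup_{p\in A}\wY(A\smin\{p\})\Big).
\]
This is an iterated mapping cone of the complexes $C_*(\wY(A'))$ with $A'\subset A$. Each $Y(A')$ is a connected simplicial abelian group with finitely generated homotopy groups. So it has the homotopy type of a CW-space with finitely many cells in each dimension, and $C_*(\wY(A'))$ is equivalent to a complex of finitely generated free $\ZZ M$-modules. We conclude that $C_*(\wY_{\le\rho_0})$ is small. By lemma~\ref{lem-defect}, so is $C_*(\wY)$.

Let $Y'\subset Y$ correspond to $C'\subset C$. It has fundamental group $M$, and $\pi_iY'=0$ for $2\le i\le m+1$. So $\wY'$ is an $(m+1)$-connected $G$-invariant simplicial subset of $\wY$. For $i\le m$, the composition
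\[
H^i(G;N)\to\Ext^i_{\ZZ G}(C_*(\wY),N)\to\Ext^i_{\ZZ G}(C_*(\wY'),N)
\]
is therefore an isomorphism, natural in $N$. Hence the first arrow is injective, and criterion (b) shows that $G$ is of type $\FP_m$.
\end{proof}

We return to the triangular groups.

\begin{lem}\label{lem-stab}
Suppose that $Q\subset R^\times$ is finitely generated and $R$ is $m$-tame over $\ZZ Q$. Let $a<a'$ be the two smallest elements of $E$. Suppose that the group $T(\{a',\dots,n\},<)$ is of type $\F_m$. Then the stabilizer in $T_n(R,Q;E)$ of every simplex of $X_n(a,a'-a-1)$ is of type $\F_m$.
\end{lem}

\begin{proof}
The modules $R^r$ are $m$-tame, so the groups $R^r\rtimes Q$ are of type $\F_m$ by proposition~\ref{prop-metab}(ii). By lemma~\ref{lem-flags} we may assume that the simplex is $R^{S_0}\subset\dots\subset R^{S_l}$. Its stabilizer is $T([n],\prec)$, where $i\prec j$ means that $i<j$ and that each of $S_0,\dots,S_l$ which contains $i$ also contains $j$. In particular, $a\prec j$ implies $j<a'$. On $\{a',\dots,n\}$ the orders $\prec$ and $<$ agree.

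We delete the indices $j<a'$ other than $a$, one at a time, using lemma~\ref{lem-peel}. None of them belongs to $E$. Suppose that one of them remains, and take a maximal $\prec$-chain through it among the remaining indices. If the least element of the chain is not $a$, that element can be deleted. If it is $a$, then the greatest element lies strictly between $a$ and $a'$, and can be deleted.

At the end we have the index set $\{a\}\cup\{a',\dots,n\}$, in which $a$ is incomparable with everything else. As $a\in E$, the corresponding group is isomorphic to $T(\{a',\dots,n\},<)$. So the stabilizer is an iterated extension of groups of type $\F_m$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
Clearly (i) implies (ii).

We prove that (iii) implies (i) by induction on $|E|$, allowing $n=1$ as well. Suppose that $|E|\le1$. If $n\ge2$, one of the indices $1$ and $n$ is not in $E$, and lemma~\ref{lem-peel} lets us delete it. Repeating this, we arrive at a group of $1\times1$ matrices, which is $Q$ or trivial. So (i) follows from proposition~\ref{prop-metab}(ii). Now suppose that $|E|\ge2$, and let $a<a'$ be its two smallest elements. Since $\gap(E\smin\{a\})\ge\gap(E)\ge m$, the inductive hypothesis shows that lemma~\ref{lem-stab} applies. Since $a'-a-1\ge m$, the poset $X_n(a,a'-a-1)$ is $(m-1)$-connected by theorem~\ref{thm-conn}. Criterion (a) gives (i).

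Finally assume (ii). For $i<j$, passing to the diagonal block with indices $i,\dots,j$ is a retraction, so these block groups are of type $\FP_m$. The set $E$ cannot contain two consecutive integers, because the corresponding block group would be the additive group of $R$. Hence $\gap(E)\ge1$, and the block group for $\{1,2\}$ is isomorphic to $R\rtimes Q$ or to $(R\rtimes Q)\times Q$. By proposition~\ref{prop-metab}(i), $R$ is $m$-tame. In particular $R$ is finitely generated over $\ZZ Q$. It is not finitely generated over $\ZZ$, so some element of $Q$ is not integral over $\ZZ$.

Suppose that $d=\gap(E)$ is less than $m$. Then $\Gamma=A_{d+2}(R,Q)$ is one of the block groups, so it is of type $\FP_{d+1}$. Let $X=X_{d+2}(1,d)$. By theorem~\ref{thm-conn} there is an exact sequence of $\ZZ\Gamma$-modules
\[
0\to H_d(X)\to C_d(X)\to\dots\to C_0(X)\to\ZZ\to0 .
\]
Each $C_i(X)$ is a finite sum of permutation modules, with stabilizers of type $\F_{d+1}$ by lemma~\ref{lem-stab}. So each $C_i(X)$ is a module of type $\FP_{d+1}$. By induction on $i$, the kernel of the arrow leaving $C_i(X)$ is of type $\FP_{d-i}$. For $i=d$ this says that $H_d(X)$ is finitely generated over $\Gamma$, and hence over $A_{d+2}(R)$. That contradicts proposition~\ref{prop-top}. So $m\le\gap(E)$.
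\end{proof}

\appendix

\section{Flags and shuffles}\label{sec-app}

Here we supply the argument for lemma~\ref{lem-marginal}. Let $X^+\subset\sW(n)$ be the poset of all submodules of nonempty proper type. It contains $X=X_n(1,n-2)$ and has the same dimension. By lemma~\ref{lem-flags}, an $(n-2)$-simplex of $X^+$ has the form $R^{S_1}u\subset\dots\subset R^{S_{n-1}}u$ with $|S_l|=l$. We record its type as an arrangement $\sigma$ of the letters $1,\dots,n$, such that $S_l$ consists of the first $l$ letters. If the simplex lies in $X$, then $\sigma$ begins with $1$.

\begin{proof}[Proof of lemma~\ref{lem-marginal}]
Consider a simplex of $X^+$ of any dimension, with terms $R^Su$ for a single $u$. Suppose that one of the sets $S$ contains $i$ but not $i+1$. Then $u_{i,i+1}$ depends only on the simplex. Indeed, two choices of $u$ differ by an element $g\in U_n(R)$ which stabilizes $R^S$, so that $g_{i,i+1}=0$, and $u\mapsto u_{i,i+1}$ is a homomorphism.

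For $0\le j\le k$, let $\sigma_j$ be obtained from $1,2,\dots,n$ by moving the letter $k+1$ by $j$ places to the left. This is a shuffle of $(1,\dots,k)$ and $(k+1,\dots,n)$, so $i$ precedes $i+1$ in $\sigma_j$ for every $i\ne k$. A simplex of type $\sigma_j$ therefore determines a point
\[
(u_{i,i+1})_{i\ne k}\in R^{n-2}.
\]
Let $\nu_j$ be the image, in the free abelian group on $R^{n-2}$, of the part of $c$ of type $\sigma_j$. We have to show that $\nu_0=0$. We know that $\nu_k=0$, because $\sigma_k$ does not begin with $1$.

Let $0\le j<k$. The arrangements $\sigma_j$ and $\sigma_{j+1}$ differ by exchanging the adjacent letters $k-j$ and $k+1$. Omitting the term of rank $k-j$ from simplices of these two types gives faces of one common type. No other $(n-2)$-simplices have faces of that type. For $i\ne k$, the pair $\{i,i+1\}$ is not the exchanged pair, so some remaining term still separates $i$ from $i+1$. Hence these faces determine points of $R^{n-2}$ too, the same points as the simplices containing them. The part of the equation $\partial c=0$ belonging to this type of face now gives $\nu_j+\nu_{j+1}=0$. Therefore $\nu_0=\pm\nu_k=0$.
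\end{proof}

\end{document}
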